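\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[a4paper,total={170mm,250mm}]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Large sum-free sets from a sifted Riesz system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of Erd\H{o}s on the largest sum-free subset of a set of $N$ non-zero integers.
We show that, for large $N$, there is always such a subset with at least $N/3+\exp(c(\log N)^{1/17})$ elements.
This improves the bound $N/3+c\log\log N$ of Bedert and shows that the excess over $N/3$ outgrows every power of $\log N$.
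For the equation $x+y+z=w$ we obtain the same excess over $N/4$.
The proof uses M\"obius inversion and the Gershgorin theorem to turn the dilates of a step function into a small perturbation
of the cosine system, while keeping a majorant with small Fourier coefficients.

{\em MSC2020 Math Subject Classifications:} 11B30, 42A05, 42C15, 11A25.
\end{abstract}

\section{Introduction}

In 1965, Erd\H{o}s \cite{Er} proved that every finite set of non-zero integers has a sum-free subset containing at least one third
of its elements. The proof takes a few lines, but it has been remarkably hard to decide by how much its conclusion can be improved.
The purpose of this paper is to show that the improvement is larger than any power of the logarithm.
We treat two equations at once.

\begin{dfn}
Let $k\in\{2,3\}$. A set $B\subset\Z$ is called $k$-sum-free if the equation $x_1+\dots+x_k=y$ has no solution with $x_1,\dots,x_k,y\in B$.
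We write $s_k(A)$ for the largest size of a $k$-sum-free subset of a finite set $A$, and $s_k(N)$ for the minimum of $s_k(A)$
over all sets $A$ of $N$ non-zero integers.
\end{dfn}

The bound $s_2(N)\ge N/3$ was raised to $(N+1)/3$ by Alon and Kleitman \cite{AK} and, for sets of positive integers, to $(N+2)/3$ by Bourgain \cite{Bo2}.
Only in 2025 did Bedert \cite{Be1} show that $s_2(N)-N/3$ is unbounded. The best lower bounds known to us are
\begin{equation}\label{eq:known}
s_2(N)\ge \frac N3+c\log\log N\qquad\text{and}\qquad s_3(N)\ge\frac N4+c\,\frac{\log N}{\log\log N},
\end{equation}
due to Bedert \cite{Be1} and Bourgain \cite{Bo2}, respectively. We refer to \cite{JW} for other equations.
In the opposite direction, $s_k(N)\le N/(k+1)+o(N)$ by \cite{EGM,Eb}.

All these lower bounds come from sums of dilates of the following step functions.

\begin{dfn}
Let $\T=\R/\Z$. For $\theta\in\T$ we put
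\[
\Psi_2(\theta)=\frac{2\pi}{\sqrt3}\Big(\frac13-\one_{(1/3,2/3)}(\theta)\Big)\qquad\text{and}\qquad
\Psi_3(\theta)=\pi\Big(\frac12-\one_{(1/4,3/4)}(\theta)\Big).
\]
\end{dfn}

If $\chi$ is the non-principal Dirichlet character modulo $k+1$, a direct calculation gives
\begin{equation}\label{eq:Fourier}
\Psi_k(\theta)=\sum_{n\ge1}\frac{\chi(n)}{n}\,2\cos(2\pi n\theta)\qquad\text{in }L_2(\T).
\end{equation}
Waves with multiplicative Fourier coefficients also appear in the theory of neural networks.
In fact, $\Psi_3$ is a multiple of the derivative of the piecewise linear sine introduced in \cite{DDFHP}.
Schneider and Vyb\'iral \cite{SV} compared the dilates of that function with the trigonometric system.
They bounded the row sums of the Gram matrix by an Euler product, applied the Gershgorin theorem, and recovered sines and cosines by M\"obius inversion.
Our treatment of \eqref{eq:Fourier} resembles this scheme. As the series $\sum 1/n$ diverges, we invert only over the small primes
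and use row sums to control what is left.

Our main result (cf.\ Theorem \ref{thm:main}) is that
\begin{equation}\label{eq:main}
s_k(N)\ge\frac{N}{k+1}+\exp\big(c(\log N)^{1/17}\big),\qquad k\in\{2,3\},
\end{equation}
for all large $N$. It improves both estimates in \eqref{eq:known}.
We do not determine the exact order of $s_k(N)-N/(k+1)$, which remains open.

Two obstacles stand in the way of \eqref{eq:main}. An upper bound for $s_k(A)$ gives a one-sided bound for $F(\theta)=\sum_{a\in A}\Psi_k(a\theta)$.
Earlier work passes from this to the $L_1$-norm of $F$. But that norm is $O(\log^2N)$ for $A=\{1,\dots,N\}$,
so such an approach cannot give more than a power of $\log N$.
One-sided bounds are known to be much stronger for cosine sums, see \cite{Bo1,Ru} and the polynomial estimates in \cite{Be2,JMTZ}.
The second obstacle is that M\"obius inversion involves both signs, and hence destroys the one-sided bound.

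We get around both by recording what survives the inversion. The sifted function has Fourier coefficients \emph{uniformly} close to integers,
and it has a majorant whose Fourier coefficients are small at every frequency except zero (Section \ref{sec:sift}).
In Sections \ref{sec:prog} and \ref{sec:general} we show that a set of frequencies with these properties cannot be large.
Section \ref{sec:sumfree} contains the proof of \eqref{eq:main}.

We write $e(\theta)=\exp(2\pi i\theta)$ and $\widehat f(m)=\int_\T f(\theta)e(-m\theta)\,d\theta$.
The letters $c$ and $C$ denote positive absolute constants, which may change from line to line, and $U\lesssim V$ means $U\le CV$.

\section{Sifted waves}\label{sec:sift}

This section collects the arithmetic part of the proof. We fix $k\in\{2,3\}$ and write $\Psi=\Psi_k$.
For $Q\ge3$, let $\Pi_Q$ be the product of the primes $p\le Q$, let ${\mathcal R}_Q$ be the set of integers $n>1$ coprime to $\Pi_Q$, and let
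\[
\rho_Q(\theta)=\sum_{n\in{\mathcal R}_Q}\frac{\chi(n)}{n}\,2\cos(2\pi n\theta).
\]
We denote the M\"obius function by $\mu$. The first lemma combines the argument of Erd\H{o}s \cite{Er} with the sifting of Bourgain \cite{Bo2}.
The only addition is that we keep the function $G_Q$, and not just its integral.

\begin{lemma}\label{lem:sift}
Let $K\ge1$ and let $A$ be a set of $N$ non-zero integers with $s_k(A)\le N/(k+1)+K$.
Put $h=\one_A+\one_{-A}$, $F(\theta)=\sum_{a\in A}\Psi(a\theta)$ and
\[
D_Q(\theta)=\sum_{j|\Pi_Q}\frac{\mu(j)\chi(j)}{j}F(j\theta),\qquad
G_Q(\theta)=\sum_{j|\Pi_Q}\frac{F(j\theta)+14K}{j}.
\]
Then
\begin{enumerate}
\item $|D_Q|\le G_Q$ and $\widehat{G_Q}(0)\lesssim K\log Q$;
\item $D_Q(\theta)=\sum_{a\ge1}h(a)\big(2\cos(2\pi a\theta)+\rho_Q(a\theta)\big)$ in $L_2(\T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta\in\R$. The set of $a\in A$ with $a\theta\in(1/3,2/3)$ modulo one is $2$-sum-free. For $k=2$ this gives $F\ge-2\pi K/\sqrt3$.
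The set of $a\in A$ with $a\theta\in(1/4,3/4)$ is the union of the two sets given by $a\theta/2\in(1/8,3/8)$ and by $a\theta/2\in(5/8,7/8)$.
Both are $3$-sum-free, so $F\ge-2\pi K$ for $k=3$. In either case $F\ge-7K$, and therefore $|F|\le F+14K$.
This proves $|D_Q|\le G_Q$. Since $F$ has mean zero, Mertens' theorem gives
$\widehat{G_Q}(0)=14K\prod_{p\le Q}(1+1/p)\lesssim K\log Q$.

By \eqref{eq:Fourier}, the coefficient of $2\cos(2\pi n\theta)$ in $\sum_{j|\Pi_Q}\mu(j)\chi(j)\Psi(j\theta)/j$ equals
\[
\frac{\chi(n)}{n}\sum_{j|\gcd(n,\Pi_Q)}\mu(j).
\]
The last sum is one if $\gcd(n,\Pi_Q)=1$ and zero otherwise. As $\Psi$ is even, the second assertion follows.
\end{proof}

Next we show that the functions $\rho_Q(a\theta)$ form a small perturbation of the cosine system, provided that $a$ is not too large.
Here we use the Gershgorin theorem as in \cite{SV}. For $m\ne0$ and $T\ge3$ we define
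\[
u(m)=\sum_{n|m,\ n\ge|m|/T}\frac1n\qquad\text{and}\qquad r(m)=\sum_{\substack{n|m,\ n\ge|m|/T\\ n\in{\mathcal R}_Q}}\frac1n .
\]

\begin{lemma}\label{lem:rows}
Let $Q\ge3$ and $\log T\le Q\le T$. Then
\begin{enumerate}
\item $u(m)\lesssim\log Q$ and $r(m)\lesssim (\log T)/Q$ for all $m\neq0$;
\item for all real numbers $\alpha_a$,
\[
\Big\|\sum_{1\le a\le T}\alpha_a\rho_Q(a\,\cdot)\Big\|_2^2\lesssim\frac{\log^2T}{Q}\sum_{1\le a\le T}\alpha_a^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both sums have at most $T$ terms, each of size at most $T/|m|$. Hence
\begin{equation}\label{eq:tail}
r(m)\le u(m)\le T^2/|m|,
\end{equation}
which proves the first assertion for $|m|>T^3$. If $|m|\le T^3$, then $m$ has at most $3\log T$ prime factors larger than $Q$. Thus
\[
1+r(m)\le\prod_{p|m,\ p>Q}\frac1{1-1/p}\le\exp\Big(\frac{6\log T}{Q}\Big)\le1+\frac{C\log T}{Q}.
\]
Multiplying this Euler product by $\prod_{p\le Q}(1-1/p)^{-1}\lesssim\log Q$, we obtain the bound for $u(m)$.

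The Gram matrix of the functions $\rho_Q(a\,\cdot)$, $1\le a\le T$, has the entries
\[
g_{a,b}=2\sum_{\substack{n,n'\in{\mathcal R}_Q\\ na=n'b}}\frac{\chi(n)\chi(n')}{nn'}.
\]
By the first assertion and \eqref{eq:tail}, its row sums satisfy
\[
\sum_{1\le b\le T}|g_{a,b}|\le2\sum_{n\in{\mathcal R}_Q}\frac{r(na)}{n}
\lesssim\frac{\log T}{Q}\sum_{n\le T^3}\frac1n+\sum_{n>T^3}\frac{T^2}{n^2}\lesssim\frac{\log^2T}{Q}.
\]
By the Gershgorin theorem \cite[Theorem 6.1.1]{HJ}, the same bound holds for the eigenvalues.
\end{proof}

In particular, if $Q$ is much larger than $\log^2T$, the sifted waves $2\cos(2\pi a\theta)+\rho_Q(a\theta)$, $1\le a\le T$,
form a Riesz sequence whose constants have ratio close to one.

To use Lemma \ref{lem:rows}, we need a set $A$ with small elements. The following reduction is due to Bedert \cite{Be1}.
We include a proof, because we need it for larger values of $K$ and for both equations.
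A finite set $\Lambda\subset\Z$ is called dissociated if no non-trivial combination of its elements with coefficients in $\{-1,0,1\}$ vanishes.
For such a set, Rudin's inequality (see \cite[Chapter 4]{TV}) states that
\begin{equation}\label{eq:Rudin}
\Big\|\sum_{\lambda\in\Lambda}e(\lambda\,\cdot)\Big\|_q\lesssim\sqrt{q|\Lambda|},\qquad q\ge2 .
\end{equation}

\begin{lemma}\label{lem:model}
Let $N$ be large, let $K\ge\log N$ and assume that $s_k(N)\le N/(k+1)+K$. Then there is a set $A$ of $N$ non-zero integers with
$s_k(A)\le N/(k+1)+K$ and $\max_{a\in A}|a|\le\exp(K^6)$.
\end{lemma}

\begin{proof}
Among all sets $A$ of $N$ non-zero integers with $s_k(A)\le N/(k+1)+K$, we choose one for which $T_0=\max_{a\in A}|a|$ is minimal.
Let $H(\theta)=\sum_{a\in A}2\cos(2\pi a\theta)$. We apply Lemma \ref{lem:sift} with $Q=N^2$.
Since $\|\rho_Q\|_2^2\le2/Q$, we have $\|D_Q-H\|_2\le2$, and so $\|H\|_1\lesssim K\log N$.

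Let $\Lambda$ be a maximal dissociated subset of $A$ and let $d=|\Lambda|$. Put $q=\log N$ and $1/q+1/q'=1$.
From $\|H\|_\infty\le2N$ we get $\|H\|_{q'}\lesssim K\log N$. H\"older's inequality and \eqref{eq:Rudin} yield
\[
d\le\sum_{\lambda\in\Lambda}\widehat H(\lambda)\lesssim K\log N\sqrt{d\log N}.
\]
Hence $d\lesssim K^5$. By maximality, every $a\in A$ is a combination of the elements of $\Lambda$ with coefficients in $\{-1,0,1\}$.

Choose a prime $p\in(2T_0,4T_0]$ and suppose that $p>(4d)^d$. By the pigeonhole principle, there is $z\in\{1,\dots,p-1\}$ such that
every $z\lambda/p$, $\lambda\in\Lambda$, is at distance less than $1/(4d)$ from an integer.
Then every $a\in A$ has a representative $a'\equiv za\pmod p$ with $|a'|<p/4\le T_0$.
The numbers $a'$ are distinct and non-zero, because $p>2T_0$.
If $a_1+\dots+a_k=a$, then $a_1'+\dots+a_k'-a'$ is a multiple of $p$ of modulus less than $p$, and so it vanishes.
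Therefore $A'=\{a':a\in A\}$ satisfies $s_k(A')\le s_k(A)$, which contradicts the minimality of $T_0$.
We conclude that $T_0<p\le(4d)^d\le\exp(K^6)$.
\end{proof}

\section{Dominated functions on progressions}\label{sec:prog}

The two preceding estimates will produce functions of the following kind. From now on, $K\ge3$ and $W\ge1$.

\begin{dfn}\label{dfn:dom}
A finitely supported function $h:\Z\to\{0,1,2\}$ is called $(K,W)$-dominated if there are $D,G\in L_1(\T)$ such that
\[
|D|\le G,\qquad\widehat G(0)\le K,\qquad\sup_{m\ne0}|\widehat G(m)|\le W,\qquad\sup_{m\in\Z}|\widehat D(m)-h(m)|\le\frac1{10}.
\]
\end{dfn}

In the application, $W$ is only a power of $\log K$. The property passes to arithmetic progressions.
Indeed, for integers $a$ and $t\ge1$ the functions
\[
D_1(\theta)=\frac1t\sum_{j=0}^{t-1}D\Big(\frac{\theta+j}{t}\Big)e\Big(-a\,\frac{\theta+j}{t}\Big),\qquad
G_1(\theta)=\frac1t\sum_{j=0}^{t-1}G\Big(\frac{\theta+j}{t}\Big)
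\]
satisfy $|D_1|\le G_1$, $\widehat{D_1}(m)=\widehat D(a+tm)$ and $\widehat{G_1}(m)=\widehat G(tm)$.
So $m\mapsto h(a+tm)$ is $(K,W)$-dominated as well.

In this section we show that the support of $h$ is sparse in every long progression.
We fix $h,D,G$ as in Definition \ref{dfn:dom}. For an integer $L\ge1$, let $\nu$ be the probability measure on $\Z$
with $\nu(x)$ proportional to $\exp(-|x|/L)$. The sum of these weights lies between $L$ and $3L$, and therefore
\begin{equation}\label{eq:nu}
\nu(0)\le\frac1L,\qquad\nu(x)\ge\frac1{9L}\quad\text{if }|x|\le L,\qquad\nu(x+y)\le\exp(|y|/L)\,\nu(x).
\end{equation}
Moreover, $\sum_x\nu(x)e(x\theta)\ge0$, since this is a multiple of a Poisson kernel.

The first lemma is a weighted form of the majorant inequality of Hardy and Littlewood \cite{HL}.

\begin{lemma}\label{lem:rare}
If $E$ is measurable and $|E|\le G$, then
\[
\nu\{x\in\Z:|\widehat E(x)|\ge3W\}\le18L^{-1/\log K}.
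\]
\end{lemma}

\begin{proof}
Let $q=2l$ be the largest even integer with $K^q\le L$. We have
\[
\sum_x\nu(x)|\widehat E(x)|^q=\int_{\T^{q}}\prod_{j=1}^lE(\theta_j)\overline{E(\theta_j')}\ \sum_x\nu(x)\,e\Big(x\sum_{j=1}^l(\theta'_j-\theta_j)\Big)\,d\theta\,d\theta'.
\]
The sum over $x$ in the integral is non-negative, so the integral can only increase if we replace $E$ by $G$. Hence
\[
\sum_x\nu(x)|\widehat E(x)|^q\le\sum_x\nu(x)|\widehat G(x)|^q\le\frac{K^q}{L}+W^q\le2W^q.
\]
By Markov's inequality, the measure in question is at most $2\cdot3^{-q}$. It remains to use $q>\log L/\log K-2$.
\end{proof}

We measure how far an integer $t$ is from being a period of $h$ by
\[
\Delta(t)=\sum_x\nu(x)\,|h(x+t)-h(x)|.
\]
For a general function, $\Delta(st)$ can be about $s$ times larger than $\Delta(t)$.
For a dominated function, the loss does not depend on $s$.
The proof compares averages of $h$ at different scales, an idea familiar from \cite{GK,GS}.

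\begin{lemma}\label{lem:mult}
If $s,t$ are positive integers with $st\le L$, then $\Delta(st)\lesssim K^2\exp(CW)\,\Delta(t)$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $J$ be the least non-negative integer with $2^Jt\ge L$, so that $2^Jt\le2L$. For $0\le j\le J$ we put
\[
M_j=\max_{0\le s\le2^j}\Delta(st),\qquad h_j(x)=4^{-j}\sum_{0\le s,s'<2^j}h\big(x+(s-s')t\big).
\]
We have to compare $M_J$ with $M_0=\Delta(t)$. By \eqref{eq:nu},
$\Delta(y+y')\le\Delta(y)+\exp(|y|/L)\Delta(y')$ and $\Delta(-y)\le\exp(|y|/L)\Delta(y)$. It follows that
\begin{equation}\label{eq:double}
M_{j+1}\le4M_j\quad(j<J),\qquad\sum_x\nu(x)|h_j(x)-h(x)|\le8M_j\quad(j\le J).
\end{equation}
As $0\le h\le2$, we also have $|h_j(x+st)-h_j(x)|\le2s/2^j$ for $s\ge0$.

\emph{Step 2.} We call two indices $i\le j\le J$ \emph{close} if $\sup_x|h_i(x)-h_j(x)|\le1/3$. We claim that then
\begin{equation}\label{eq:close}
M_j\lesssim M_i.
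\end{equation}
For $j<4$ this follows from \eqref{eq:double}. Let $j\ge4$ and $0\le s\le2^{j-4}$. Then
\[
|h_i(x+st)-h_i(x)|\le\frac23+\frac18<\frac45\qquad\text{for all }x.
\]
Since $h$ takes integer values, this implies
\[
|h(x+st)-h(x)|\le5\,|h(x)-h_i(x)|+5\,|h(x+st)-h_i(x+st)|.
\]
We sum against $\nu$ and use \eqref{eq:nu} and \eqref{eq:double} to get $M_{j-4}\lesssim M_i$.
Four applications of \eqref{eq:double} now give \eqref{eq:close}.

\emph{Step 3.} Let $\Phi_j(\theta)=|2^{-j}\sum_{0\le s<2^j}e(st\theta)|^2$. Then
$\Phi_{j+1}(\theta)=\Phi_j(\theta)\cos^2(\pi2^jt\theta)\le\Phi_j(\theta)$.
The Fourier coefficients of $D\Phi_j$ differ from $h_j$ by at most $1/10$. If $i<j$ are not close, we therefore have
\begin{equation}\label{eq:far}
\int_\T G\,(\Phi_i-\Phi_j)\ge\int_\T|D|\,(\Phi_i-\Phi_j)\ge\frac13-\frac15>\frac18 .
\end{equation}
The Fourier coefficients of $\Phi_j$ are non-negative, their sum is one, and $\widehat{\Phi_j}(0)=2^{-j}$.
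For $j_0=\lceil\log_2K\rceil$ this gives
\begin{equation}\label{eq:mass}
\int_\T G\,\Phi_{j_0}\le2^{-j_0}K+W\le2W.
\end{equation}

By \eqref{eq:double}, $M_j\le4K^2\Delta(t)$ for $j\le\min(j_0,J)$, so we may assume that $j_0<J$.
Given $j_l$, let $j_{l+1}$ be the least index in $(j_l,J]$ which is not close to $j_l$, and stop if there is none.
By \eqref{eq:far} and \eqref{eq:mass}, we stop after at most $16W$ steps.
By \eqref{eq:double} and \eqref{eq:close}, $M_{j_{l+1}}\le4M_{j_{l+1}-1}\lesssim M_{j_l}$.
The last index of the sequence is close to $J$. Altogether, $M_J\le C^{16W+1}M_{j_0}$.
\end{proof}

Together, the two lemmas give the main result of this section.

\begin{thm}\label{thm:prog}
Let $h$ be $(K,W)$-dominated and let $X=\supp h$. Then every finite arithmetic progression $P\subset\Z$ satisfies
\[
|X\cap P|\le\big(K\exp(W)\big)^{C}\,|P|^{1-\sigma}\qquad\text{for some }\sigma\ge\frac{c}{W^4\log K}.
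\]
\end{thm}

We first comment on the statement and on the plan of the proof.

\begin{rem}
\begin{enumerate}
\item Some dependence on $W$ is necessary. The indicator function of $\{1,\dots,N\}$ is $(C\log N,C\log N)$-dominated,
as one sees by taking the Dirichlet kernel for $D$ and $G=|D|$.
\item The proof has four steps. In the first, we choose an interval on which $X$ is dense, and next to which it is less dense.
By Lemma \ref{lem:mult}, $h$ then has no short approximate period. In the second and third steps, we deduce that the values of $h$
display the sign pattern of a Hadamard matrix at many places. The fourth step shows that this contradicts Lemma \ref{lem:rare}.
\item The passage from the absence of approximate periods to a shattered set, by random sampling, is a known device from the theory
of VC-dimension. For its use in abelian groups, see \cite{AFZ} and also \cite{Si}.
\end{enumerate}
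\end{rem}

\emph{Proof of Theorem \ref{thm:prog}: Step 1.}\\
As domination passes to progressions, it is enough to consider intervals. We may assume that $X\ne\emptyset$.
Let $n$ be the power of two with $64W^2\le n<128W^2$ and put
\[
\sigma=\frac1{7n^2\log K}.
\]
We choose an interval $I$ of integers which maximizes $\Theta=|X\cap I|/|I|^{1-\sigma}$, and translate $h$ so that $I=\{1,\dots,L\}$.
We use the measure $\nu$ belonging to this $L$. Put $Z=L^\sigma$.
Then $\Theta\ge1$ by comparison with a single point, and $\Theta\le Z$ because $|X\cap I|\le L$.
Hence it suffices to derive a contradiction from the assumption
\begin{equation}\label{eq:Z}
Z\ge\big(K\exp(W)\big)^{C_1},
\end{equation}
where $C_1$ is a sufficiently large absolute constant.

We have $|X\cap I|\ge L/Z$. Comparing $I$ with the interval $I\cup(I+L)$, we find that
\[
|X\cap(I+L)|\le(2^{1-\sigma}-1)|X\cap I|\le(1-\sigma)|X\cap I|.
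\]
Put $B=\lceil Z^{4n}\rceil$. Since $L\ge Z^{7n^2}$ and $\sigma\ge1/Z$, we have $B\le\sigma L/(2Z)$.
Let $1\le t\le B$ and $s=\lfloor L/t\rfloor$. The interval $I+st$ has at most $t$ points outside $I+L$.
So there are at least $\sigma|X\cap I|-t\ge\sigma L/(2Z)$ points $x\in I$ with $h(x)\ne0$ and $h(x+st)=0$.
By \eqref{eq:nu}, $\Delta(st)\ge\sigma/(18Z)$. Lemma \ref{lem:mult} and \eqref{eq:Z} now yield $\Delta(t)\ge Z^{-2}$.
Using \eqref{eq:nu} and $0\le h\le2$, we conclude that
\begin{equation}\label{eq:sep}
\nu\{x:h(x+b)\ne h(x+b')\}\ge\frac1{6Z^2}\qquad\text{for }1\le b<b'\le B.
\end{equation}

\medskip
\emph{Proof of Theorem \ref{thm:prog}: Step 2.}\\
Take a Sylvester--Hadamard matrix of order $n$ and delete its constant row.
We obtain an $(n-1)\times n$ matrix $(\varepsilon_{l,j})$ with entries $\pm1$, with vanishing row sums and with operator norm $\sqrt n$.

Let $R=\lceil Z^3\rceil$ and let $x_1,\dots,x_R$ be independent random integers with distribution $\nu$. For $1\le b\le B$ we consider the sets
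\[
S_b=\{(i,v):h(x_i+b)\ge v\}\subset\{1,\dots,R\}\times\{1,2\}.
\]
By \eqref{eq:sep}, the probability that two of them coincide is at most $B^2\exp(-Z/6)$.
This is less than $1/2$, because $n\le128\log^2Z$ and $Z$ is large.

Suppose that the sets $S_b$ are distinct. The Sauer--Shelah lemma \cite{Sau} states that a family of more than $\sum_{i<d}\binom{M}{i}$
subsets of an $M$-element set shatters some $d$-element set, i.e., cuts out all of its subsets.
As $B>(2R+1)^n$, our family shatters a set $\{(i_l,v_l):1\le l\le n-1\}$.
The indices $i_l$ are distinct, since $(i,2)\in S_b$ implies $(i,1)\in S_b$.
In particular, there are $b_1,\dots,b_n\in\{1,\dots,B\}$ such that $(i_l,v_l)\in S_{b_j}$ exactly when $\varepsilon_{l,j}=1$.
In other words, $x_{i_l}$ belongs to
\[
Y_l=\Big\{x\in\Z:\ \varepsilon_{l,j}\Big(h(x+b_j)-v_l+\frac12\Big)\ge\frac12\ \text{ for }j=1,\dots,n\Big\}
\]
for every $l$. There are at most $(2R)^{n-1}B^n\le Z^{5n^2}$ choices of the numbers $i_l,v_l,b_j$.
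For each fixed choice with distinct $i_l$, the event that $x_{i_l}\in Y_l$ for all $l$ has probability $\prod_l\nu(Y_l)$.
By the union bound, we can fix $v_l$ and $b_j$ so that
\begin{equation}\label{eq:prod}
\prod_{l=1}^{n-1}\nu(Y_l)\ge\frac12Z^{-5n^2}.
\end{equation}

\medskip
\emph{Proof of Theorem \ref{thm:prog}: Step 3.}\\
We now align the sets $Y_l$. Let $a_1,\dots,a_{n-1}$ be independent with distribution $\nu$, and put
\[
Y=\{x\in\Z:x+a_l\in Y_l\text{ for all }l\}.
\]
If $|x|\le L$, then by \eqref{eq:nu} the probability of $x+a_l\in Y_l$ is at least $\nu(Y_l)/3$.
Furthermore, $\nu\{|x|\le L\}\ge2/9$. By \eqref{eq:prod}, the expectation of $\nu(Y)$ is at least $3^{-n-2}Z^{-5n^2}$.
We can therefore fix $a_1,\dots,a_{n-1}$ with
\begin{equation}\label{eq:Y}
\nu(Y)\ge Z^{-6n^2}.
\end{equation}

\medskip
\emph{Proof of Theorem \ref{thm:prog}: Step 4.}\\
We define
\[
E(\theta)=\frac{D(\theta)}{n\sqrt{n-1}}\sum_{l=1}^{n-1}\sum_{j=1}^n\varepsilon_{l,j}\,e(-a_l\theta)\,e(-b_j\theta).
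\]
The double sum has modulus at most $\sqrt{n-1}\cdot\sqrt n\cdot\sqrt n$, and so $|E|\le G$.
Let $x\in Y$. Since the row sums of $(\varepsilon_{l,j})$ vanish,
\[
\sum_{l,j}\varepsilon_{l,j}h(x+a_l+b_j)=\sum_{l,j}\varepsilon_{l,j}\Big(h(x+a_l+b_j)-v_l+\frac12\Big)\ge\frac{n(n-1)}2 .
\]
Replacing $h$ by $\widehat D$ changes each term by at most $1/10$. Hence
\[
|\widehat E(x)|\ge\frac25\sqrt{n-1}\ge\frac25\sqrt{63}\,W>3W\qquad\text{for all }x\in Y.
\]
Lemma \ref{lem:rare} gives $\nu(Y)\le18L^{-1/\log K}=18Z^{-7n^2}$. This contradicts \eqref{eq:Y}.\hfill$\square$

\section{Dominated functions of small norm}\label{sec:general}

In this section we remove the progression from Theorem \ref{thm:prog}, under an additional assumption on the $L_2$-norm of $D$.
We need three results from additive combinatorics. Let $X\subset\Z$ be finite and non-empty, let $M\ge3$, and let ${\mathcal E}(X)$
be the number of solutions of $x_1+x_2=x_3+x_4$ in $X$.
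\begin{itemize}
\item[(i)] (Balog--Szemer\'edi--Gowers, see \cite[Chapter 2]{TV}.) If ${\mathcal E}(X)\ge|X|^3/M$, then there is $X'\subset X$ with
$|X'|\ge M^{-C}|X|$ and $|X'+X'|\le M^C|X'|$.
\item[(ii)] (Pl\"unnecke--Ruzsa, see \cite[Chapter 6]{TV}.) If $|X+X|\le M|X|$, then $|3X-2X|\le M^5|X|$.
\item[(iii)] (Sanders \cite[Theorem 1.1]{Sa}.) If $|X+X|\le M|X|$, then $2X-2X$ contains a proper symmetric generalized arithmetic progression
of dimension at most $C\log^6M$ and of size at least $\exp(-C\log^7M)|X|$.
\end{itemize}
Here $2X=X+X$ and $3X=X+X+X$.

\begin{thm}\label{thm:general}
Let $h,D,G$ be as in Definition \ref{dfn:dom} and let $X=\supp h$ be non-empty. If $\|D\|_2^2\le K|X|$, then
\[
\log|X|\lesssim W^4(W+\log K)\log^7K.
\]
\end{thm}

\begin{proof}
\emph{Step 1.} We find a progression in which $X$ is dense.
The fourth power of the $L_4$-norm of $\sum_{m\in X}e(m\theta)$ equals ${\mathcal E}(X)$. By H\"older's inequality,
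\[
\frac9{10}|X|\le\Big|\sum_{m\in X}\widehat D(m)\Big|\le{\mathcal E}(X)^{1/4}\|D\|_1^{1/2}\|D\|_2^{1/2}
\le{\mathcal E}(X)^{1/4}K^{3/4}|X|^{1/4}.
\]
Thus ${\mathcal E}(X)\ge|X|^3/K^4$. We choose $X'\subset X$ by (i) and apply (iii) to it.
The longest side of the resulting generalized progression is an arithmetic progression $P\subset2X'-2X'$ with
\begin{equation}\label{eq:length}
\log|X|\lesssim\log^6K\,\log|P|+\log^7K.
\end{equation}
By (ii), $|X'+P|\le K^C|X'|$. On the other hand,
\[
\sum_{y\in X'+P}|X'\cap(y-P)|=|X'|\,|P|.
\]
Therefore some progression $y-P$ contains at least $K^{-C}|P|$ elements of $X$.

\emph{Step 2.} We apply Theorem \ref{thm:prog} to $y-P$ and obtain $|P|^\sigma\le(K\exp(W))^C$. This means that
\[
\log|P|\lesssim W^4(W+\log K)\log K,
\]
and the result follows from \eqref{eq:length}.
\end{proof}

\begin{rem}
The assumption on $\|D\|_2$ cannot be dropped. Consider the Riesz products
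$R_\pm(\theta)=\prod_{j=1}^N\big(1\pm\frac12\cos(2\pi3^j\theta)\big)$.
The functions $D=2(R_+-R_-)$ and $G=2(R_++R_-)$ show that the indicator function of $\{\pm3^j:1\le j\le N\}$ is $(4,1)$-dominated for every $N$.
In our application, the missing bound is supplied by the Gershgorin estimate of Lemma \ref{lem:rows}.
\end{rem}

\section{Sum-free sets}\label{sec:sumfree}

It remains to check that a set without large sum-free subsets gives rise to a dominated function.

\begin{thm}\label{thm:main}
There are absolute constants $c>0$ and $N_0$ with the following property. Let $k\in\{2,3\}$ and $N\ge N_0$.
Then every set of $N$ non-zero integers has a $k$-sum-free subset with at least
\[
\frac N{k+1}+\exp\big(c(\log N)^{1/17}\big)
\]
elements.
\end{thm}

\begin{proof}
Let $N$ be large and put
\[
K=\max\Big(\log N,\ s_k(N)-\frac N{k+1}\Big),\qquad T=\exp(K^6),\qquad Q=K^{13}.
\]
By Lemma \ref{lem:model}, there is a set $A\subset[-T,T]$ of $N$ non-zero integers with $s_k(A)\le N/(k+1)+K$.
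Let $h$, $F$, $D=D_Q$ and $G=G_Q$ be as in Lemma \ref{lem:sift}.
The function $h$ takes values in $\{0,1,2\}$, and its support $X$ has at least $N$ elements.
We have $|D|\le G$ and $\widehat G(0)\lesssim K\log K$.

Let $m\ne0$. By \eqref{eq:Fourier} and Lemma \ref{lem:rows},
\[
|\widehat F(m)|=\Big|\sum_{n|m}\frac{\chi(n)}{n}\,h\Big(\frac mn\Big)\Big|\le2u(m)\lesssim\log K.
\]
Consequently,
\[
|\widehat G(m)|\le\sum_{j|\gcd(m,\Pi_Q)}\frac{|\widehat F(m/j)|}{j}\lesssim\log K\prod_{p\le Q}\Big(1+\frac1p\Big)\lesssim\log^2K.
\]
The second assertion of Lemma \ref{lem:sift}, combined with Lemma \ref{lem:rows}, gives
\[
|\widehat D(m)-h(m)|\le2r(m)\lesssim K^{-7}\qquad\text{and}\qquad
\|D\|_2^2\lesssim\Big(1+\frac{\log^2T}{Q}\Big)\sum_{a\ge1}h(a)^2\lesssim N.
\]
We also have $\widehat D(0)=h(0)=0$. As $K$ is large, $h$ is $(K^2,C\log^2K)$-dominated and $\|D\|_2^2\le K^2|X|$.
Theorem \ref{thm:general} yields
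\[
\log N\lesssim\log^8K\cdot\log^2K\cdot\log^7K=\log^{17}K.
\]
Hence $K\ge\exp(c(\log N)^{1/17})$. For large $N$ this exceeds $\log N$, and so $K=s_k(N)-N/(k+1)$.
\end{proof}

\begin{rem}
We have not tried to optimize the exponent $1/17$, and a better form of (iii) would increase it.
Our argument does not reach a power of $N$, because the sifting forces $W$ to grow with $K$.
It remains open whether $s_2(N)\ge N/3+N^c$ for some $c>0$ and all large $N$.
\end{rem}

\end{document}
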